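\documentclass[letterpaper, reqno, 11pt]{amsart}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{conjecture}{Conjecture}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\LL}{\mathcal{L}}

\begin{document}
\title[On the conjectures of Zygmund and Stein]{On the conjectures of Zygmund and Stein for semialgebraic vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the semialgebraic case, in every dimension, of the conjectures of Zygmund and Stein on the maximal function and the Hilbert transform along a Lipschitz vector field. Both operators are bounded on $L^p$, $1<p<\infty$, with bounds that depend on the field only through its complexity. The proof combines the method that Katz and Rogers introduced for the polynomial Wolff axioms with Cartwright's theorem on multivalent functions and the Littlewood--Paley theory of semigroups.
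\end{abstract}

\maketitle

\section{Introduction}

Let $v:\R^n\to\R^n$ be a Lipschitz vector field. After multiplying by a constant, we may suppose that its Lipschitz constant is at most one, and we do so throughout. The maximal function and the truncated Hilbert transforms along $v$ are
$$M_vf(x)=\sup_{0<r\le 1/2}\frac1{2r}\int_{-r}^r|f(x+tv(x))|\,dt,\qquad H_{v,\delta}f(x)=\int_{\delta<|t|\le 1/2}f(x+tv(x))\,\frac{dt}t.$$
Nikodym sets show that some regularity of $v$ is needed for these operators to be bounded. The restriction $|t|\le1/2$ prevents the segments from focusing. The following conjecture is attributed to Zygmund for $M_v$ and to Stein for $H_{v,\delta}$. It is usually posed for fields of constant length, and any small constant may take the place of $1/2$; see \cite{LL} for its history in the plane.

\begin{conjecture}\label{ZS}
For every $n\ge2$, the operators $M_v$ and $H_{v,\delta}$ are of weak type $(2,2)$, with bounds that depend only on $n$.
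\end{conjecture}

With $n=2$, Bourgain \cite{B} bounded the maximal function for real analytic fields, and further cases were treated by Lacey and Li \cite{LL}, Bateman and Thiele \cite{BT}, and Guo \cite{G}. Proofs of the planar conjecture have appeared very recently, in a preprint of OpenAI \cite{O} for the Hilbert transform and in a preprint of Long \cite{L} for both operators. Long also treats Lipschitz fields of hyperplanes in higher dimensions.

For vector fields with $n\ge3$, the strongest general results of which we are aware require $v$ to be smooth. Christ, Nagel, Stein and Wainger \cite{CNSW} assume a curvature condition. Stein and Street~\cite{SS} assume a finite generation condition, which they verify for all real analytic fields. These estimates are local, and both the bounds and the admissible length of the segments depend on the field.

We will consider fields whose graph is a semialgebraic set. These include the piecewise polynomial and piecewise rational Lipschitz fields with finitely many semialgebraic pieces, which need not be differentiable.

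\begin{thm}\label{main}
Let $n,E\ge2$ be integers and $1<p<\infty$. Then there is a constant $C(n,E,p)$ such that
$$\|M_vf\|_p+\sup_{\delta>0}\|H_{v,\delta}f\|_p\le C(n,E,p)\|f\|_p$$
for every semialgebraic vector field $v$ on $\R^n$ with complexity at most $E$ and Lipschitz constant at most one.
\end{thm}

This does not settle Conjecture~\ref{ZS} for arbitrary Lipschitz fields with $n\ge3$. That would follow by approximation if the constant could be taken independent of $E$, which our argument does not give. A semialgebraic field is analytic off a hypersurface, so \cite{SS} applies to sufficiently short segments near almost every point. The difficulty is that the segments may approach or cross this hypersurface, and that the local bounds could degenerate as they do so.

The main idea comes from the proof of the polynomial Wolff axioms by Katz and Rogers \cite{KR}. They use quantifier elimination to make auxiliary choices semialgebraically. They then observe that the Jacobian of $x\mapsto F(x)+tG(x)$ is a polynomial in $t$, and so is rarely small, while B\'ezout's theorem bounds the multiplicity of the map. We apply this to the segments $x+tR(x)v(x)$, where $R(x)$ is the distance, in complex time, from $x$ to an algebraic hypersurface containing the singularities of~$v$. The necessary facts about semialgebraic functions are collected in the second section.

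In the third section, we use the argument of Katz and Rogers to treat the times $|t|\gtrsim R(x)$. No cancellation is needed there, and the dyadic scales can be summed absolutely.

In the fourth section, we show that an average over a shorter segment is H\"older continuous along the field, in an $L^2$ sense. As in \cite{CNSW, SS}, we compose the operator many times with its adjoint and compare the resulting paths with iterated commutators. Since the higher derivatives of $v$ are not controlled, we cannot appeal to compactness or to a Noetherian property. Instead we show that, off an exceptional set that contributes little, the commutators are generated in a bounded number of steps with controlled coefficients.

In the final section, we sum the short scales. For this we build a diffusion semigroup from the field and use the bootstrapping argument of Nagel, Stein and Wainger \cite{NSW}.

\section{Semialgebraic functions, quantifier elimination and Cartwright's theorem}

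A set is semialgebraic if it can be described by a finite Boolean combination of polynomial equations and inequalities. Its complexity is the least possible sum of the degrees in such a description. A function is semialgebraic if its graph is, and it is given the complexity of its graph. We call a quantity \emph{bounded} if it is bounded in terms of $n$ and $E$ (and $p$, when there is one), and we write $a\lesssim b$ if $a\le Cb$ with $C$ bounded. From now on, \emph{all semialgebraic sets and functions have bounded complexity}. This convention is justified by the following theorem; see \cite{BCR}.

\begin{thm}[Tarski]\label{Tarski}
A set defined from semialgebraic sets by a first order formula is semialgebraic. Its complexity is bounded in terms of the length of the formula and the complexities of the sets that appear in it.
\end{thm}

In particular, inverses, compositions and derivatives of semialgebraic functions are semialgebraic. Real parameters appearing in a definition do not affect the bound on its complexity.

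We will also use the following standard facts from \cite{BCR}. A semialgebraic set has a bounded number of connected components, and differs from its interior by a null set. A semialgebraic function is $C^1$ off a closed semialgebraic null set, and its graph lies in the zero set of a nonzero polynomial of bounded degree. The domain of a semialgebraic function of one variable splits into a bounded number of points and intervals on which the function is continuous and monotone. Finally, a semialgebraic function on $(0,1]$ grows at most polynomially at zero.

If $\Psi$ is a semialgebraic $C^1$ map from an open set $X\subset\R^{n+1}$ to $\R^{n+1}$, then each fibre has a bounded number of isolated points. This is the form of B\'ezout's theorem that we need. By the area formula, it yields
\begin{equation}\label{area}
\int_Xg(\Psi)\,|\det D\Psi|\lesssim\int_{\R^{n+1}}g,\qquad g\ge0.
\end{equation}
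We also recall that a nonzero polynomial $q$ of degree at most $d$ satisfies
\begin{equation}\label{remez}
\big|\big\{s\in I:|q(s)|\le\beta\sup\nolimits_I|q|\big\}\big|\le C(d)\beta^{1/d}|I|
\end{equation}
on every interval $I$.

\begin{lem}\label{log}
Let $0<t_1\le t_2$ and $0<\beta\le1$. If $u:[t_1,t_2]\to[-1,1]$ is semialgebraic and $C^1$, with $|tu'(t)|\ge\beta$ throughout, then $\log(t_2/t_1)\lesssim\log(2/\beta)$.
\end{lem}

\begin{proof}
Let $\Theta(\beta)$ be the supremum of $t_2/t_1$ over all such functions with the given bound on their complexity. As $u$ is monotone, we have $\Theta(\beta)\le e^{2/\beta}<\infty$. The planar sets of a given complexity form finitely many families, parametrised by the coefficients of the defining polynomials. Thus $\Theta$ is semialgebraic by Theorem~\ref{Tarski}. It is also nonincreasing, and so $\Theta(\beta)\le C\beta^{-C}$.
\end{proof}

The following theorem is due to Cartwright \cite{Ca}; see also \cite[Chapter 2]{H}. Its use for algebraic functions is in the spirit of Roytwarf and Yomdin \cite{RY}.

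\begin{thm}[Cartwright]\label{Cartwright}
Let $g$ be holomorphic in the unit disc. Suppose that $g$ is constant, or takes no value more than $d$ times. Then
$$\sup_{|t|\le2/3}|g(t)|\le C(d)\max_{0\le j\le d}|g^{(j)}(0)|.$$
\end{thm}

This applies, with $d$ bounded, whenever the restriction of $g$ to the real diameter is semialgebraic. Indeed, we then have $F(t,g(t))=0$ throughout the disc for an irreducible polynomial $F$ of bounded degree, and $F(\cdot,c)$ can vanish identically only if $g\equiv c$.

\begin{lem}\label{onevar}
Let $u=(u_1,\dots,u_n)$ be a semialgebraic function on a subset of $\R$. Then there are a bounded integer $d$ and a set $\Sigma\subset\R$ of bounded cardinality with the following property. If $t$ is in the domain of $u$ and $\operatorname{dist}(t,\Sigma)\ge4\rho>0$, then $u$ is defined and analytic on $[t-\rho,t+\rho]$, and
\begin{equation}\label{logder}
\rho|u_i'(t)|\lesssim|u_i(t)|,\qquad i=1,\dots,n.
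\end{equation}
Moreover, every real linear combination $g$ of the $u_i$ satisfies
\begin{equation}\label{jet}
|g(t)|+\rho|g'(t)|\lesssim\max_{0\le j\le d}\rho^j|g^{(j)}(t')|\quad\text{whenever }|t'-t|\le\rho.
\end{equation}
\end{lem}

\begin{proof}
For each $i$, take a squarefree polynomial $\sum_jF_j(t)z^j$, of positive degree in $z$, that vanishes on the graph of $u_i$. Let $\Sigma$ consist of the boundary points of the domain, the discontinuities of $u$, and the real parts of the complex zeros of the discriminants and of the nonzero coefficients $F_j$. Over the disc of radius $4\rho$ about $t$ the roots are finite and simple, so $u_i$ extends holomorphically to this disc. The extension is either identically zero or nowhere zero.

On the concentric disc of radius $2\rho$, each $|F_j|$ is comparable to $|F_j(t)|$. At a nonzero root, two of the terms $F_jz^j$ are nonzero and of comparable size. Thus $|u_i|$ is everywhere comparable to one of the numbers $|F_j(t)/F_l(t)|^{1/(l-j)}$. By continuity it is comparable to $|u_i(t)|$ throughout, and \eqref{logder} follows from Cauchy's estimate. For \eqref{jet}, apply Theorem~\ref{Cartwright} in the disc of radius $3\rho$ about $t'$, and then Cauchy's estimate in the disc of radius $\rho$ about $t$.
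\end{proof}

We now fix $v$ as in Theorem~\ref{main} and write
$$\gamma_t(x)=x+tv(x),\qquad \tau_tf=f\circ\gamma_t,\qquad J(x,t)=\det(I+tDv(x)).$$
For $|t|\le1/2$, the maps $\gamma_t$ are bi-Lipschitz homeomorphisms of $\R^n$ with $2^{-n}\le J\le2^n$ and $|J-1|\lesssim|t|$. In particular the $\tau_t$ are uniformly bounded on every $L^p$.

\begin{lem}\label{defR}
There is a nonzero polynomial $P$ of bounded degree with the following properties. The field $v$ is real analytic on $\Omega=\{x:P(x)\ne0\}$. For $x\in\Omega$, let
$$R(x)=\inf\big\{|t|:t\in\mathbb{C},\ P(x+tv(x))=0\big\}\in(0,\infty].$$
Then $v(\gamma_t(x))$ and $Dv(\gamma_t(x))$ extend holomorphically in $t$ from $(-R(x),R(x))$ to the disc $|t|<R(x)$.
\end{lem}

\begin{proof}
For each component $v_i$, take a squarefree polynomial $F_i(x,z)$ that vanishes on its graph. Let $P$ be the product of the leading coefficients and the discriminants of the $F_i$ with respect to $z$. Near any point of $\mathbb{C}^n$ where $P\neq0$, the roots are distinct holomorphic functions of $x$. As $v_i$ is continuous, it coincides with one of them near each point of $\Omega$. This germ can be continued, along with its derivatives, over the disc $\{x+tv(x):|t|<R(x)\}$. For real $t$, the continuation agrees with $v_i$ by continuity.
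\end{proof}

The function $R$ is semialgebraic where it is finite, and we set $R=0$ on the null set $\R^n\setminus\Omega$. For $k\ge1$, we define
$$T_kf=\frac12\int_{-1}^1\tau_{2^{-k}t}f\,dt,\qquad H_kf=\int_{1/2<|t|\le1}\tau_{2^{-k}t}f\,\frac{dt}t,\qquad \chi_k=\mathbf{1}_{\{R>2^{2-k}\}}.$$
Then $M_vf\le2\sup_kT_k|f|$ and $|H_kf|\le4T_k|f|$. Also, $H_{v,\delta}f$ differs from a partial sum of $\sum_kH_kf$ by $O(M_vf)$. The term $k=1$ is harmless, so we suppose that $k\ge2$ from now on. We write $\|\cdot\|$ for the operator norm on $L^2$.

\section{Proof of Theorem~\ref{main} with $|t|\gtrsim R(x)$}

Given a semialgebraic set $X$ and a semialgebraic function $r:X\to(0,1/2]$, we consider the averages of variable length
$$A_rf(x)=\frac{\mathbf{1}_X(x)}2\int_{-1}^1f\big(x+sr(x)v(x)\big)\,ds.$$
After discarding a null set, we may suppose that $X$ is an open subset of $\Omega$ and that $r$ is $C^1$. Although $r$ may vary rapidly, the Jacobian
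$$J_r(x,s)=\det\big(I+sD(rv)(x)\big)$$
is a polynomial in $s$, of degree at most $n$, with $J_r(x,0)=1$.

\begin{lem}\label{single}
For $1<p\le\infty$, we have $\|A_rf\|_p\lesssim\|f\|_p$.
\end{lem}

\begin{proof}
Let $F\subset\R^n$ be measurable, let $0<\alpha<1$, and put $\beta=c\alpha^{n+1}$. If $c$ is small enough, then by \eqref{remez} the set of $s\in[-1,1]$ with $|sJ_r(x,s)|<\beta$ has measure at most $\alpha$, for every $x$. Let $\mathcal{U}$ be the set of $(x,t)$ for which $s=t/r(x)$ satisfies $|s|\le1$ and $|sJ_r(x,s)|\ge\beta$. Using $|t|\le r(x)$, and changing variables to $y=\gamma_t(x)$, we find that
$$\alpha\,|\{A_r\mathbf{1}_F>\alpha\}|\le\iint_{\mathcal U}\mathbf{1}_F(\gamma_t(x))\,dx\frac{dt}{|t|}\lesssim\int_F\int\mathbf{1}_{\mathcal U}\big(\gamma_t^{-1}(y),t\big)\frac{dt}{|t|}\,dy.$$

Fix $y$, and write $x(t)=\gamma_t^{-1}(y)$ and $u(t)=t/r(x(t))$. The inner integral is over a bounded number of intervals, on which $|u|\le1$. Writing $W=(I+tDv)^{-1}v$, we have $x'(t)=-W$ and
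$$J_r=\det\big(I+tDv+u\,v\otimes\nabla r\big)=(1+u\,\nabla r\cdot W)\,J,$$
where $J_r$ is evaluated at $(x(t),u(t))$. Therefore
$$|tu'(t)|=|u|\,|1+u\,\nabla r\cdot W|=|uJ_r|/J\ge2^{-n}\beta.$$
By Lemma~\ref{log}, the inner integral is $\lesssim\log(2/\alpha)$. Thus $A_r$ is of restricted weak type $(p,p)$ for every $p>1$, and the lemma follows by interpolation.
\end{proof}

For $\lambda>0$, let $N_\lambda$ be the operator $A_r$ with $r=\lambda R$ and $X=\{0<\lambda R\le1/2\}$. The following theorem says that averages over segments much longer than $R(x)$ are small.

\begin{thm}\label{long}
For $1<p<\infty$, there is a constant $c(n,E,p)>0$ such that
$$\|N_\lambda f\|_p\lesssim\min(1,\lambda^{-c})\|f\|_p.$$
\end{thm}

\begin{proof}
Let $D=\deg P$. By Lemma~\ref{single} and interpolation, it is enough to treat $\lambda\ge1$ and $p=n+D+2$. We write $\Gamma(x,s)=x+sR(x)v(x)$, whose Jacobian in $x$ is $J_R(x,s)$, and
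$$q_x(s)=\frac{P(\Gamma(x,s))}{P(x)}=\prod_i\Big(1-\frac s{z_i}\Big),\qquad\min_i|z_i|=1.$$
Note that $|q_x(s)|\le(1+|s|)^D$, and that $|q_x(s)|\ge2^{-D}$ when $|s|\le1/2$. As $q_x(0)=1$ and $q_x$ vanishes somewhere on the unit circle, $q_x'$ has a coefficient of size $\gtrsim1$. The same is true of $J_R(x,\cdot)$, and hence of their product, which has degree less than $D+n$. If we fix $D+n$ equally spaced points in $(0,1/2]$, then by Lagrange interpolation one of them, $\kappa$, satisfies
\begin{equation}\label{kappa}
|q_x'(\kappa)J_R(x,\kappa)|\gtrsim1.
\end{equation}
Partitioning $X$ semialgebraically and discarding a null set, we may suppose that $\kappa$ is independent of~$x$, that $X$ is open, and that $R$ is $C^1$.

We now add a coordinate which measures how close the starting point is to the zero set of $P$. Define
$$\theta(x)=P(\Gamma(x,\kappa)),\qquad\Psi(x,s)=\big(\Gamma(x,s),\theta(x)\big),\qquad w_x(s)=\frac{\det D\Psi(x,s)}{\theta(x)}.$$
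Then $|\theta(x)|$ is comparable to $|P(x)|$, and $w_x$ is a polynomial of degree at most $n$. At $s=\kappa$, we have $\nabla\theta=\nabla P(\Gamma)D_x\Gamma$. Subtracting the corresponding combination of the first $n$ rows of $D\Psi$ from the last, that row becomes $(0,\dots,0,-P(x)q_x'(\kappa))$. By \eqref{kappa}, it follows that
$$|w_x(\kappa)|=|J_R(x,\kappa)q_x'(\kappa)/q_x(\kappa)|\gtrsim1.$$
Both $w_x$ and $w_xq_x$ therefore have supremum $\gtrsim1$ on $[-\lambda,\lambda]$. Writing $\omega_x=|w_x|\min(1,|q_x|)$, and recalling that $p-1>n+D$, we deduce from \eqref{remez} that
$$\frac1{2\lambda}\int_{-\lambda}^\lambda\omega_x(s)^{-1/(p-1)}\,ds\lesssim1.$$
By H\"older's inequality, this gives
$$\|N_\lambda f\|_p^p\lesssim\frac1\lambda\int_X\int_{-\lambda}^\lambda|f(\Gamma(x,s))|^p\,\omega_x(s)\,ds\,dx.$$

Finally we change variables to $(y,\theta)=\Psi(x,s)$. Here $|q_x(s)|$ is comparable to $|P(y)/\theta|$, and it is at most $(2\lambda)^D$. By \eqref{area}, we obtain
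$$\|N_\lambda f\|_p^p\lesssim\frac1\lambda\int|f(y)|^p\int_{|\theta|\gtrsim\lambda^{-D}|P(y)|}\min\Big(1,\frac{|P(y)|}{|\theta|}\Big)\frac{d\theta}{|\theta|}\,dy\lesssim\frac{\log(2\lambda)}\lambda\|f\|_p^p,$$
as required.
\end{proof}

Suppose that $m\ge2$ and $0<R(x)\le2^{2-k}$. Let $\lambda$ be the power of two for which $\lambda R(x)/2<2^{-m}\le\lambda R(x)$. Then $\lambda\ge2^{k-m-2}$ and $T_m|f|(x)\le2N_\lambda|f|(x)$, and different values of $m$ give different values of $\lambda$. Summing Theorem~\ref{long} over $\lambda$, we obtain
\begin{equation}\label{nonlocal}
\Big\|\sum_{k\ge2}(1-\chi_k)T_k|f|\Big\|_p\lesssim\|f\|_p,\qquad1<p<\infty,
\end{equation}
and also
\begin{equation}\label{hardy}
\|(1-\chi_k)T_m\|\lesssim2^{-c(k-m)},\qquad 2\le m\le k+2.
\end{equation}
By \eqref{nonlocal}, it remains to prove Theorem~\ref{main} with $T_k$ and $H_k$ replaced by $\chi_kT_k$ and $\chi_kH_k$.

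\section{A single scale with $|t|\lesssim R(x)$}

\begin{thm}\label{regular}
There is a constant $\varepsilon(n,E)\in(0,1)$ such that, if $B$ is $\chi_kT_k$, $\chi_kH_k$, or the adjoint of either, then
$$\|B(\tau_s-I)\|\lesssim(2^k|s|)^\varepsilon,\qquad|s|\le2^{-k}.$$
\end{thm}

For this section we replace $v$ by $2^{-k}v$, which multiplies $R$ by $2^k$. Then $\|Dv\|\le1/4$, and we must prove the bound $|s|^\varepsilon$, for $|s|\le1$, for an operator of the form
\begin{equation}\label{form}
f\mapsto\int f(\gamma_t(x))\,w(x,t)\,dt
\end{equation}
and for its adjoint. Here $w$ is semialgebraic, $|w|\le2$, and $w$ vanishes unless $R(x)>4$ and $|t|\le1$.

We use the description of \eqref{form} by two foliations, as in \cite{TW}. In $\R^n\times(-2,2)$, the \emph{leaves} of the first kind are the curves $t\mapsto(x,t)$, and those of the second kind are the curves $t\mapsto(\gamma_t^{-1}(y),t)$. On $\Z=\Omega\times(-2,2)$, they are the integral curves of
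$$Z_1=\partial_t,\qquad Z_2=\partial_t-W\cdot\nabla_x,\qquad\text{where}\quad G=I+tDv(x),\quad W=G^{-1}v(x).$$
Note that $G$ and $G^{-1}$ are bounded. We regard a map $Y:\Z\to\R^n$ as a vector field with no $\partial_t$ component, so that $W=Z_1-Z_2$. The change of variables $(x,t)\mapsto(\gamma_t(x),t)$ takes $Z_2$ to $\partial_t$ and $Y$ to $GY$. Hence
$$\nabla_1Y:=[Z_1,Y]=Z_1Y,\qquad\nabla_2Y:=[Z_2,Y]=G^{-1}Z_2(GY).$$
Let $\B_l$ be the set of fields $\nabla_{a_1}\cdots\nabla_{a_j}W$ with $0\le j\le l$. By the Jacobi identity, any iterated commutator of the fields $\partial_t^jW=\nabla_1^jW$ is a linear combination of elements of some $\B_l$, with universal coefficients.

The first lemma is the only place where we use the restriction $R(x)>4$.

\begin{lem}\label{finite}
There is a bounded integer $L\ge n+1$ with the following property. If $R(x)>4$ and $|s|,|t|\le1$, then the vectors
$$W(x,s)\qquad\text{and}\qquad G(x,t)^{-1}W(\gamma_t(x),s)$$
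are linear combinations, with bounded coefficients, of the vectors $Y(x,t)$ with $Y\in\B_L$.
\end{lem}

\begin{proof}
Let $v_j=(Dv)^jv$, which is a constant multiple of $\partial_t^jW(\cdot,0)$. By the Cayley--Hamilton theorem, $W(y,s)$ is a combination of $v_0(y),\dots,v_{n-1}(y)$ with bounded coefficients. It therefore suffices to express
$$U(x,t')=G(x,t')^{-1}v_j(\gamma_{t'}(x)),\qquad|t'|\le1,\quad j<n,$$
in the required form.

By Lemma~\ref{defR}, $U(x,\cdot)$ is holomorphic in the disc of radius four. Applying Theorem~\ref{Cartwright} to $\ell(U(x,\cdot))$, for an arbitrary real linear functional $\ell$, we get
$$|\ell(U(x,t'))|\lesssim\max_{i\le d}|\ell(\partial_t^iU(x,0))|.$$
By duality, $U(x,t')$ is a combination of the vectors $\partial_t^iU(x,0)$, $i\le d$, with bounded coefficients. Now $GU$ is constant on leaves of the second kind, so $\nabla_2U=0$, that is, $\partial_tU=[W,U]$. Differentiating this repeatedly, and using $U(\cdot,0)=v_j$, we see that each $\partial_t^iU(x,0)$ is a universal combination of vectors $Y(x,0)$ with $Y\in\B_l$ and $l$ bounded.

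It remains to move from $(x,0)$ to $(x,t)$. For $Y\in\B_l$ and some bounded $m$, the field $J^mY$ is a polynomial in $t$ of bounded degree. Since $J(x,0)=1$, Taylor's formula gives the finite sum
$$Y(x,0)=\sum_i\frac{(-t)^i}{i!}\,\partial_t^i(J^mY)(x,t).$$
The $t$-derivatives of $J$ are bounded and $\partial_t^iY\in\B_{l+i}$, so this has the required form.
\end{proof}

Let $\eta>0$ be a small parameter. We write $a\lessapprox b$ if $|a|\lesssim\eta^{-C}b$ with $C$ bounded. We call a set \emph{thin} if it is a union of a bounded number of semialgebraic sets, each of which meets every leaf of one of the two kinds in a set of $t$-measure $\lesssim\eta$. If $w$ is supported in one of these sets, then \eqref{form} has norm $\lesssim1$ on both $L^1$ and $L^\infty$, and norm $\lesssim\eta$ on one of them. Thus a thin set contributes an operator of norm $\lesssim\eta^{1/2}$ on $L^2$.

If $u$ is a semialgebraic $C^1$ function on an open subset of $\Z$, then \eqref{logder}, applied on each leaf, shows that
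\begin{equation}\label{generic}
|Z_1u|+|Z_2u|\lesssim\eta^{-1}|u|
\end{equation}
off a thin set. This will substitute for bounds on the derivatives of $v$.

\begin{lem}\label{frame}
Up to a null set, $\Z$ is a union of a bounded number of open semialgebraic sets $A$ with the following property. There are fields $Y_1,\dots,Y_m\in\B_n$, with $0\le m\le n$ and $Y_1=W$ if $m\ge1$, which are linearly independent on $A$. Every field of $\B_L$ is a linear combination of them on $A$, and off a thin set the coefficients are $\lessapprox1$.
\end{lem}

\begin{proof}
At each point we choose the fields greedily. If $W=0$ we take $m=0$, and otherwise we take $Y_1=W$. Given $Y_1,\dots,Y_j$, with span $V_j$, we take $Y_{j+1}$ to be one of the fields $\nabla_aY_i$, with $a\in\{1,2\}$ and $i\le j$, that is farthest from $V_j$. We stop when they all lie in $V_j$. Breaking ties by a fixed ordering, we partition $\Z$ according to the choices made, and let $A$ be the interior of one of the pieces. If $m=0$, then all the fields vanish on $A$, so we suppose that $m\ge1$. On $A$ we can write
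$$Y_j=e_j+\sum_{i<j}y_{ji}Y_i,\qquad\nabla_aY_i=\sum_{l\le m}c_{ai}^lY_l,$$
where $e_j$ is orthogonal to $V_{j-1}$, and all of the functions are analytic and semialgebraic.

Removing a thin set, we may suppose that \eqref{generic} holds for the entries of $G$, the components of the~$e_j$, the $y_{ji}$, the $c_{ai}^l$, and the derivatives of the $c_{ai}^l$ along $Z_1$ and $Z_2$ up to order $L$. Since $\nabla_2e_j=Z_2e_j+G^{-1}(Z_2G)e_j$, and $G$ and $G^{-1}$ are bounded, we then have
\begin{equation}\label{ej}
|\nabla_ae_j|\lessapprox|e_j|.
\end{equation}
This is where the Lipschitz condition plays its main role.

Let $\mathcal{M}_j$ denote the combinations of $Y_1,\dots,Y_j$ with coefficients $\lessapprox1$, where the implicit constants may grow at each of the finitely many steps below. Put $e_{m+1}=0$. We claim that, for $j=1,\dots,m$,
\begin{equation}\label{claim}
|e_{j+1}|\lessapprox|e_j|,\quad\text{and the orthogonal projection of $\nabla_aY_i$ to $V_j$ lies in $\mathcal{M}_j$ whenever $i\le j$.}
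\end{equation}
Suppose that this holds for all smaller values of $j$. For $2\le l\le j$, the field $Y_l$ is one of the $\nabla_aY_i$ with $i<l$, and so $y_{li}\lessapprox1$. Thus $e_1,\dots,e_j\in\mathcal{M}_j$. By the maximality in the choice of $Y_j$, each $\nabla_aY_i$ with $i<j$ lies within $|e_j|$ of $\mathcal{M}_{j-1}$. For $i=j$, we have
$$\nabla_aY_j=\nabla_ae_j+\sum_{i<j}(Z_ay_{ji})Y_i+\sum_{i<j}y_{ji}\nabla_aY_i.$$
Using \eqref{generic} and \eqref{ej}, we conclude that for every $i\le j$,
$$\nabla_aY_i\in\mathcal{M}_{j-1}+\xi\quad\text{for some }\xi\text{ with }|\xi|\lessapprox|e_j|.$$
This gives $|e_{j+1}|\lessapprox|e_j|$. The projection of $\xi$ to $V_j$ is $\sum_{l\le j}|e_l|^{-2}(\xi\cdot e_l)e_l$, which lies in $\mathcal{M}_j$ because $|e_j|\lessapprox|e_l|$ for $l\le j$. This proves \eqref{claim}.

Taking $j=m$, we find that $c_{ai}^l\lessapprox1$. By \eqref{generic}, the same is true of the derivatives of the $c_{ai}^l$ up to order $L$. The coefficients of a field of $\B_L$ are universal polynomials in these, which completes the proof.
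\end{proof}

Next we consider paths that follow the two kinds of leaves alternately. We fix a power of two $M$ such that $N=2M-1\ge2n^2+1$. Given $z_0\in\Z$ and $h\in\R^N$, let $z_j$ be the point obtained by flowing from $z_{j-1}$ for time $h_j$ along $Z_{a_j}$. Here $a_1,a_2,\dots$ is either of the two alternating sequences. We write $\Phi(h)=z_N$, and note that $\Phi$ is semialgebraic.

\begin{lem}\label{paths}
There are a number $\rho=\eta^{C_1}$, with $C_1\ge1$ bounded, and a semialgebraic set $\mathcal{G}\subset\Z$, whose complement is the union of a thin set and a null set, with the following property. If $z_0\in\mathcal{G}$, then $\Phi$ maps $[-\rho,\rho]^N$ analytically into $\Z$. For all $h$ outside a proportion $\lesssim\eta^{1/d}$ of this cube, where $d$ is bounded, every vector $Y(\Phi(h))$ with $Y\in\B_L$ is a linear combination of $\partial_1\Phi(h),\dots,\partial_N\Phi(h)$ with coefficients $\lessapprox1$.
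\end{lem}

\begin{proof}
Fix a set $A$ from Lemma~\ref{frame}, and remove the thin set of that lemma. Choose $C_1$ so that $|c_{ai}^l|\lesssim\eta^{-C_1}$ on what remains. We also remove the points at which \eqref{jet} fails, for some $Y\in\B_n$, either for $u=Y$ on the leaf of the first kind or for $u=GY$ on the leaf of the second kind. This set is semialgebraic by Theorem~\ref{Tarski}, and thin by Lemma~\ref{onevar}. Call the remaining set $A_0$.

Let $A_{j+1}$ consist of the points of $A_j$ from which both flows stay in $A_j$ for time $\rho$ in either direction. A leaf meets $A_j$ in a bounded number of intervals, so $A_j\setminus A_{j+1}$ is thin. We let $\mathcal{G}$ be the union of the sets $A_N$. The paths starting in $A_N$ then remain in $A_0$. If $m=0$ there is nothing more to prove.

We transport vectors and linear functionals along a path using the differentials of the flows. On~$\R^n$, a step along $Z_1$ acts as the identity, and a step along $Z_2$ from $z$ to $z'$ acts as $G(z')^{-1}G(z)$. A vector $\sum_ib_iY_i$ is transported along $Z_a$ by solving $\dot b_l=-\sum_ic_{ai}^lb_i$. By Gr\"onwall's inequality and the choice of $\rho$, transport along any part of the path is bounded, with bounded inverse, in the frames $Y_1,\dots,Y_m$.

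Consider a single step along $Z_a$ from $z\in A_0$. Let $\ell$ be a functional at $z$, let $\ell_h$ be its transport, and let $Y\in\B_n$. The function $g(h)=\ell_h\big(Y(e^{hZ_a}z)\big)$ is a linear combination of the components of $Y$ or of $GY$ along the leaf, and $g'(0)=\ell(\nabla_aY(z))$. By \eqref{jet}, the interval $[-\rho,\rho]$ splits into a bounded number of intervals, on each of which $\rho^j|g^{(j)}|\gtrsim|g(0)|+\rho|g'(0)|$ for some $j\le d$. The sublevel set estimate of van der Corput then shows that
\begin{equation}\label{step}
|g(h)|\ge\eta\big(|\ell(Y(z))|+\rho|\ell(\nabla_aY(z))|\big)
\end{equation}
for all $h$ outside a proportion $\lesssim\eta^{1/d}$ of $[-\rho,\rho]$.

Let $\mu_l$ be the maximum of $|\ell(Y)|$ over $Y\in\B_l$. Any two consecutive steps include one along each field. Hence, by \eqref{step}, if $1\le l\le n$, the value of $\mu_{l-1}$ after two steps is at least $\eta^2\rho$ times the value of $\mu_l$ before them. Iterating, we see that if $\max_i|\ell(Y_i)|=1$ initially, then
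\begin{equation}\label{block}
|\ell(W)|\ge(\eta^2\rho)^n\quad\text{after $2n$ steps,}
\end{equation}
outside a proportion $\lesssim\eta^{1/d}$ of the choices of these steps.

For $b=1,\dots,m$, let $\xi_b$ be the transport of $W(z_{2nb})$ along the path. Having fixed the first $2n(b-1)$ steps, choose a functional $\ell$ at $z_{2n(b-1)}$ that annihilates $\xi_1,\dots,\xi_{b-1}$ and has $\max_i|\ell(Y_i)|=1$. We apply \eqref{block} to it, and measure the vectors in the frame at $\Phi(h)$. By Fubini's theorem, for all $h$ outside a proportion $\lesssim\eta^{1/d}$ of the cube, each $\xi_b$ is at distance $\gtrsim(\eta^2\rho)^n$ from the span of its predecessors. The $\xi_b$ are also bounded in this frame. By Cramer's rule and Lemma~\ref{frame}, every $Y(\Phi(h))$ with $Y\in\B_L$ is then a combination of the $\xi_b$ with coefficients $\lessapprox1$.

Finally, for $1\le j<N$, the vectors $\partial_j\Phi$ and $\partial_{j+1}\Phi$ are the transports of $Z_1(z_j)$ and $Z_2(z_j)$, in some order. Since $W=Z_1-Z_2$, we have $\xi_b=\pm(\partial_{2nb}\Phi-\partial_{2nb+1}\Phi)$.
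\end{proof}

\begin{proof}[Proof of Theorem~\ref{regular}]
Write $S=\tau_s-I$. At the cost of an error of norm $\lesssim\eta^{1/2}$, we replace $w$ by $w\mathbf{1}_{\mathcal G}$. We cover $[-1,1]$ by $\lesssim\rho^{-1}$ disjoint intervals $I$ of length $\rho$. It then suffices to bound $\|KS\|$, where $K$ is the operator
$$f\mapsto\frac1\rho\int_If(\gamma_t(x))\,(w\mathbf{1}_{\mathcal G})(x,t)\,dt$$
or its adjoint. Note that $K$ and $S$ have norm $\lesssim1$ on every $L^p$. Repeatedly using the inequality $\|QS\|^2\le\|S\|\,\|Q^*QS\|$, we obtain
\begin{equation}\label{power}
\|KS\|\lesssim\|(K^*K)^MS\|^{1/(2M)}.
\end{equation}

Let $f\in C_c^\infty(\R^n)$. The value of $(K^*K)^MSf$ at a point is an average over $2M$ times in $I$. The first time determines a point $z_0$, which must lie in $\mathcal{G}$, and the differences $h_j$ of consecutive times determine an alternating path from $z_0$. Thus this value is an average of integrals of the form
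$$\mathcal{I}=\rho^{-N}\int_{[-\rho,\rho]^N}(F_s-F_0)(\Phi(h))\,\varphi(h)\,dh.$$
Here $F_\sigma(x,t)=f(\gamma_\sigma(\gamma_t(x)))$ in the first case, and $F_\sigma(x,t)=f(\gamma_\sigma(x))$ in the adjoint case. The weight $\varphi$ is a product of values of $w\mathbf{1}_{\mathcal G}$, $1/J$ and $\mathbf{1}_I$. It is bounded and semialgebraic, and it vanishes unless $w(\Phi(h))\ne0$.

The set of $h$ for which the conclusion of Lemma~\ref{paths} holds, with the constants of that lemma, is semialgebraic. Its complement contributes $\lesssim\eta^{1/d}\|f\|_\infty$, so we may suppose that $\varphi$ vanishes there. Where $\varphi\ne0$, the chain rule shows that $\partial_\sigma F_\sigma$ is the derivative of $F_\sigma$ along
$$G(x,t)^{-1}W(\gamma_t(x),\sigma)\qquad\text{or}\qquad W(x,\sigma),$$
respectively. By Lemmas~\ref{finite} and~\ref{paths}, it follows that
$$(\partial_\sigma F_\sigma)(\Phi(h))=\sum_{j=1}^Nb_j(h,\sigma)\,\partial_j(F_\sigma\circ\Phi)(h),\qquad b_j\lessapprox1.$$
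Taking the coefficient vector of least length, we may suppose that the $b_j$ are semialgebraic. On each line parallel to the $j$th axis, $b_j\varphi$ has a bounded number of monotone pieces, and so has total variation $\lessapprox1$. As $F_\sigma\circ\Phi$ is Lipschitz, we can integrate by parts on each such line. Integrating in $\sigma$ from $0$ to $s$, we obtain
$$|\mathcal{I}|\lesssim\big(\eta^{1/d}+\eta^{-C}|s|\big)\|f\|_\infty.$$

This bounds the total variation of the measures that represent $(K^*K)^MS$, and hence its norm on~$L^\infty$. Its norm on $L^1$ is $\lesssim1$. We interpolate, take $\eta=|s|^{1/(2C)}$ (we may suppose that $|s|$ is small), and use \eqref{power} to complete the proof.
\end{proof}

\section{Proof of Theorem~\ref{main} with $|t|\lesssim R(x)$}

We return to the original normalisation of $v$. The operators $\tau_s\tau_s^*$ and $\tau_s^*\tau_s$ are multiplications by functions of the form $1+O(|s|)$, and
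\begin{equation}\label{adjoint}
\tau_s^*-I=-(\tau_s-I)\tau_s^*+(\tau_s\tau_s^*-I)=-\tau_s^*(\tau_s-I)+(\tau_s^*\tau_s-I).
\end{equation}
By the first identity, Theorem~\ref{regular} also holds with $\tau_s^*$ in place of $\tau_s$. Taking adjoints, each of the four operators $B$ in that theorem satisfies
\begin{equation}\label{holder}
\|(\tau_s-I)B\|\lesssim\min\big(1,(2^k|s|)^\varepsilon\big),\qquad|s|\le1/2.
\end{equation}

To construct Littlewood--Paley operators adapted to the field, we consider the quadratic form
$$\mathcal{E}(f)=\|f\|_2^2+\int_{-1/2}^{1/2}\|\tau_sf-f\|_2^2\,\frac{ds}{|s|^{1+\varepsilon}}.$$
It is finite on $C_c^\infty(\R^n)$, it is closed by Fatou's lemma, and it does not increase when $f$ is composed with a contraction that fixes zero. Thus $\mathcal{E}(f)=\|\LL^{1/2}f\|_2^2$ for a self-adjoint operator $\LL\ge I$. By the Beurling--Deny criteria \cite[Section 1.3]{D}, the operators $e^{-u\LL}$ preserve positivity and are contractions on every $L^p$. We can therefore use the following theorem of Stein \cite{S}, in the generality established by Cowling \cite{Co}.

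\begin{thm}[Stein]\label{Stein}
Let $e^{-u\LL}$ be a semigroup of self-adjoint operators on $L^2$ that are contractions on $L^1$ and $L^\infty$. Then, for $1<p<\infty$,
$$\Big\|\sup_{u>0}|e^{-u\LL}f|\Big\|_p\le C(p)\|f\|_p,\qquad\Big\|\int_0^\infty a(u)\LL e^{-u\LL}f\,du\Big\|_p\le C(p)\|a\|_\infty\|f\|_p.$$
\end{thm}

We define
$$S_0=0,\qquad S_j=\exp(-2^{-\varepsilon j}\LL)\quad(j\ge1),\qquad\Delta_j=S_{j+1}-S_j\quad(j\ge0),$$
with $\Delta_j=0$ for $j<0$. The $\Delta_j$ are positive semidefinite and sum strongly to the identity on $L^2$. Writing $Q_j=\Delta_j^{1/2}$, the spectral theorem gives
\begin{equation}\label{spectral}
\sum_j\|Q_jf\|_2^2=\|f\|_2^2,\qquad\|\LL^{\pm1/2}Q_j\|\lesssim2^{\pm\varepsilon j/2}.
\end{equation}
The sums $\sum_j\pm\Delta_j$ are of the form appearing in Theorem~\ref{Stein}, with $|a|\le1$. By Khintchine's inequality, it follows that
\begin{equation}\label{square}
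\Big\|\Big(\sum_j|\Delta_jf|^2\Big)^{1/2}\Big\|_p\lesssim\|f\|_p,\qquad1<p<\infty.
\end{equation}

\begin{lem}\label{orth}
Let $U_k$ be $\chi_kT_k-S_k$, $\chi_kH_k$, or the adjoint of either. Then, for some $c(n,E)>0$,
$$\|U_kQ_j\|\lesssim2^{-c|j-k|}.$$
\end{lem}

\begin{proof}
Suppose first that $j\ge k$. By \eqref{holder}, each of the four operators $B$ satisfies $\mathcal{E}(B^*f)\lesssim2^{\varepsilon k}\|f\|_2^2$, and the same is true of $S_k$ by the spectral theorem. Hence, by \eqref{spectral},
$$\|U_kQ_j\|\le\|\LL^{1/2}U_k^*\|\,\|\LL^{-1/2}Q_j\|\lesssim2^{-\varepsilon(j-k)/2}.$$

Now suppose that $0\le j\le k$. For $m\ge2$, let $V$ be $T_m-I$, $H_m$, the adjoint of either, or $S_m-I$. We claim that $\|Vf\|_2\lesssim2^{-\varepsilon m/2}\mathcal{E}(f)^{1/2}$. For $T_m-I$ and $H_m$ this is the Cauchy--Schwarz inequality, since they are averages of $\tau_s-I$, over $|s|\le2^{-m}$, against bounded weights. For their adjoints we also use the second identity in \eqref{adjoint}, and for $S_m-I$ we use the spectral theorem. Thus
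\begin{equation}\label{smooth}
\|VQ_j\|\lesssim2^{-\varepsilon(m-j)/2}.
\end{equation}
Taking $m=k$, this proves the lemma with $\chi_k$ replaced by one. To restore the cutoff, on either side, it is enough to bound $\|(1-\chi_k)Q_j\|$. With $m=\lfloor(j+k)/2\rfloor+2$, we have
$$\|(1-\chi_k)Q_j\|\le\|(I-T_m)Q_j\|+\|(1-\chi_k)T_m\|\lesssim2^{-c(k-j)},$$
by \eqref{smooth} and \eqref{hardy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We take $f\in L^2\cap L^p$, as we may, and begin with the maximal function. Let $B_k$ denote either the family $\chi_kT_k$ or the family $T_k^*\chi_k$, and let $U_k=B_k-S_k$. Then
\begin{equation}\label{dominate}
\sup_k|B_kf|\le\sup_k|S_kf|+\sum_{l\in\mathbb{Z}}\mathcal{S}_lf,\qquad\text{where}\quad\mathcal{S}_lf=\Big(\sum_k|U_k\Delta_{k+l}f|^2\Big)^{1/2}.
\end{equation}
By Lemma~\ref{orth} and \eqref{spectral}, we have $\|\mathcal{S}_lf\|_2\lesssim2^{-c|l|}\|f\|_2$. Together with Theorem~\ref{Stein}, this shows that $\sup_k|B_kf|$ is bounded on $L^2$, and hence on $L^q$ for $2\le q\le\infty$.

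Suppose that it is bounded on $L^q$ for some $1<q<\infty$. As the $B_k$ preserve positivity, the map $(f_k)\mapsto(B_kf_k)$ is then bounded on $L^q(\ell^\infty)$. It is also bounded on $L^1(\ell^1)$. By interpolation,
\begin{equation}\label{vector}
\Big\|\Big(\sum_k|B_kf_k|^2\Big)^{1/2}\Big\|_{p_0}\lesssim\Big\|\Big(\sum_k|f_k|^2\Big)^{1/2}\Big\|_{p_0},\qquad\frac1{p_0}=\frac12\Big(1+\frac1q\Big),
\end{equation}
and the same holds for $S_k$. By \eqref{square}, the $\mathcal{S}_l$ are therefore uniformly bounded on $L^{p_0}$. Interpolating with the $L^2$ estimate and summing in \eqref{dominate}, we find that $\sup_k|B_kf|$ is bounded on $L^p$ for $p_0<p\le2$. Finitely many repetitions of this step reach any $p>1$. Combined with \eqref{nonlocal}, this proves the estimate for $M_v$.

We now know \eqref{vector} for both families and all $1<p_0<2$. By duality, it holds for $B_k=\chi_kT_k$ and all $1<p_0<\infty$. Since $|\chi_kH_kf|\le4\chi_kT_k|f|$, it also holds for $\chi_kH_k$. For any finite set $\mathcal{K}$ of indices, we decompose
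$$\sum_{k\in\mathcal{K}}\chi_kH_k=\sum_{l,l'\in\mathbb{Z}}\mathcal{H}_{l,l'},\qquad\mathcal{H}_{l,l'}=\sum_{k\in\mathcal{K}}\Delta_{k+l'}\,\chi_kH_k\,\Delta_{k+l}.$$
By the Cauchy--Schwarz inequality, \eqref{vector}, and \eqref{square} on $L^{p_0}$ and its dual, the $\mathcal{H}_{l,l'}$ are uniformly bounded on every $L^{p_0}$ with $1<p_0<\infty$. On the other hand, by \eqref{spectral} and Lemma~\ref{orth}, applied both to $\chi_kH_k$ and to its adjoint,
$$\|\mathcal{H}_{l,l'}\|\le\sup_k\|Q_{k+l'}\,\chi_kH_k\,Q_{k+l}\|\lesssim2^{-c\max(|l|,|l'|)}.$$
Interpolating and summing, we see that $\sum_{k\in\mathcal{K}}\chi_kH_k$ is bounded on $L^p$, uniformly in $\mathcal{K}$. The terms $(1-\chi_k)H_k$ are controlled by \eqref{nonlocal}, and the error in passing from a partial sum to $H_{v,\delta}$ is controlled by $M_v$. This completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BT} M. Bateman and C. Thiele, $L^p$ estimates for the Hilbert transforms along a one-variable vector field, \emph{Anal. PDE} \textbf{6} (2013), 1577--1600.

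\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, Berlin, 1998.

\bibitem{B} J. Bourgain, A remark on the maximal function associated to an analytic vector field, in \emph{Analysis at Urbana I}, London Math. Soc. Lecture Note Ser. 137, Cambridge Univ. Press, 1989, 111--132.

\bibitem{Ca} M. L. Cartwright, Some inequalities in the theory of functions, \emph{Math. Ann.} \textbf{111} (1935), 98--118.

\bibitem{CNSW} M. Christ, A. Nagel, E. M. Stein and S. Wainger, Singular and maximal Radon transforms: analysis and geometry, \emph{Ann. of Math.} \textbf{150} (1999), 489--577.

\bibitem{Co} M. G. Cowling, Harmonic analysis on semigroups, \emph{Ann. of Math.} \textbf{117} (1983), 267--283.

\bibitem{D} E. B. Davies, \emph{Heat kernels and spectral theory}, Cambridge Univ. Press, 1989.

\bibitem{G} S. Guo, Hilbert transform along measurable vector fields constant on Lipschitz curves: $L^2$ boundedness, \emph{Anal. PDE} \textbf{8} (2015), 1263--1288.

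\bibitem{H} W. K. Hayman, \emph{Multivalent functions}, second edition, Cambridge Univ. Press, 1994.

\bibitem{KR} N. H. Katz and K. M. Rogers, On the polynomial Wolff axioms, \emph{Geom. Funct. Anal.} \textbf{28} (2018), 1706--1716.

\bibitem{LL} M. Lacey and X. Li, On a conjecture of E. M. Stein on the Hilbert transform on vector fields, \emph{Mem. Amer. Math. Soc.} \textbf{205} (2010), no. 965.

\bibitem{L} Z. Long, Zygmund's differentiation conjecture and directional Hilbert transforms, arXiv:2612.22769.

\bibitem{NSW} A. Nagel, E. M. Stein and S. Wainger, Differentiation in lacunary directions, \emph{Proc. Nat. Acad. Sci. U.S.A.} \textbf{75} (1978), 1060--1062.

\bibitem{O} OpenAI, A uniform Hilbert transform estimate for Lipschitz directions, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{RY} N. Roytwarf and Y. Yomdin, Bernstein classes, \emph{Ann. Inst. Fourier} \textbf{47} (1997), 825--858.

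\bibitem{S} E. M. Stein, \emph{Topics in harmonic analysis related to the Littlewood--Paley theory}, Ann. of Math. Studies 63, Princeton Univ. Press, 1970.

\bibitem{SS} E. M. Stein and B. Street, Multi-parameter singular Radon transforms III: real analytic surfaces, \emph{Adv. Math.} \textbf{229} (2012), 2210--2238.

\bibitem{TW} T. Tao and J. Wright, $L^p$ improving bounds for averages along curves, \emph{J. Amer. Math. Soc.} \textbf{16} (2003), 605--638.

\end{thebibliography}

\end{document}
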